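# Large balls in nilpotent groups have no uniform error term, and the Sard conjecture fails for Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Pansu's theorem, word balls in a nilpotent group have $c\,n^d+o(n^d)$ elements. It has been conjectured that the error is always $O(n^{d-1})$. We show that for every $\alpha>0$ it can exceed $n^{d-\alpha}$ for all large $n$. The same holds in universal covers of Riemannian nilmanifolds. A simpler form of the construction gives a Carnot group in which every point is the endpoint of an abnormal curve from the identity.

## 1. Introduction

Vernicos [Ve, Question 2] asks how precisely one can describe the volume of large balls in a universal cover. In the nilpotent case the leading term is due to Pansu [Pa]. For a nilpotent group with a finite symmetric generating set $S\ni1$, and for the universal cover of a closed Riemannian nilmanifold,
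$$|S^n|\sim c_S\,n^d,\qquad \operatorname{vol}B_g(\rho)\sim \operatorname{Asvol}(g)\,\rho^d,$$
where $d$ is the homogeneous dimension.

For word metrics in step $s$, the following bounds on the error are known:

- $O(n^{d-1})$ for $s\le2$, by Stoll [St];
- $O(n^{d-2/(3s)})$ in general, by Breuillard and Le Donne [BLD];
- $O(n^{d-1/s})$ in general, by Gianella [Gi].

The conjecture that the error is always $O(n^{d-1})$ is stated in [BLD], where it is called folklore. Bodart [Bo] disproved an auxiliary conjecture that had been proposed as a route to it. We show that the volume conjecture itself is false, and that no exponent independent of the step can replace it.

**Theorem A.** For every $\alpha>0$ there are a torsion-free nilpotent group and a finite symmetric generating set $S\ni 1$ such that
$$|S^n|\ge c_S\,n^d+n^{d-\alpha}\quad\text{for all large } n.$$

**Theorem B.** For every $\alpha>0$ there is a closed nilmanifold with a smooth Riemannian metric $g$ whose universal cover satisfies
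$$\operatorname{vol}B_g(\rho)\ge \operatorname{Asvol}(g)\,\rho^d+\rho^{d-\alpha}\quad\text{for all large }\rho.$$

Both follow from the existence of very rough Carnot–Carathéodory balls.

**Theorem C.** For every $\alpha>0$ there is a rational Carnot group, with an $\ell^\infty$ norm on its first layer, whose unit ball $B_1$ satisfies
$$\operatorname{vol}(B_1I_\varepsilon\setminus B_1)\ge\varepsilon^\alpha\quad\text{for all small }\varepsilon>0 .$$
Here $I_\varepsilon=\exp([-\varepsilon,\varepsilon]Z)$, and $Z$ is a rational central vector in a layer of degree $s\ge3$.

In particular, $\partial B_1$ has Euclidean box codimension at most $\alpha$.

A horizontal curve is *abnormal* if it is a critical point of the endpoint map. The Sard conjecture says that the endpoints of the abnormal curves from a given point form a null set. Agrachev [Ag, Problem III] asked whether a regular value must even exist.

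For Carnot groups the conjecture is known in step 2 and in several other classes [LMOPV, BV, LLNPR]. Lerario, Rizzi and Tiberio [LRT] recently found a $C^\infty$ counterexample, and Wang and Zelenko [WZ] an equiregular one. Both use flat functions, and [LRT] leaves the real-analytic and Carnot cases open. We settle both cases.

**Theorem D.** There is a Carnot group whose endpoint map has no regular values.

Our groups have very large step and dimension. We do not decide the volume conjecture in step 3, or the Sard conjecture for sub-Riemannian length minimizers.

**The idea.** A polynomial control system loads a number into a register $c$, in a way that is insensitive to small changes of the control. It then adds a polynomial multiple of $c$ to a variable $z$, and finally overwrites the register. The resulting group element remembers $c$ only through a few Taylor coefficients of a polynomial, and its other coordinates are free.

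For Theorem D, the register receives an arbitrary real vector through infinitely many digits. This is the mechanism of Kupka's example [Ku], also used in [LRT], which we realize with polynomials. For Theorem C, the register receives sums of fractions with denominators at most $K$. This takes time polynomial in $K$ and produces a grid of exponentially small mesh.

## 2. Graded systems

Let $G$ be a simply connected nilpotent Lie group, and let $X_1,\dots,X_q$ be left-invariant fields generating its Lie algebra. The *endpoint* of a control $u:[0,T]\to\mathbb R^q$ is $\gamma(T)$, where $\gamma(0)=1$ and $\dot\gamma=\sum u_iX_i$.

A control is *admissible* if $|u_i|\le1$ for all $i$. The endpoints of admissible controls on $[0,T]$ form a compact symmetric neighbourhood $B_T$ of $1$, and $B_TB_{T'}=B_{T+T'}$. If $G$ is Carnot and the $X_i$ are a basis of its first layer, then $B_T$ is the ball for the $\ell^\infty$ norm, and is a dilate of $B_1$. We call $G$ *rational* if the $X_i$ generate a $\mathbb Q$-form of its Lie algebra.

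Give the coordinates of a Euclidean space positive integer *weights*. A *graded system* is a finite, linearly independent set of polynomial vector fields, each homogeneous and lowering weights by one. Their flows generate a Carnot group of triangular polynomial transformations, acting on the right. It is rational if the fields have rational coefficients.

### Base systems

Fix $M\ge2$. A *base system* is a graded system in coordinates $(\xi,c)$, with $c\in\mathbb R^J$, together with a positive integer *order* for each coordinate of $\xi$. Write $|\beta|$ for the resulting order of the monomial $\xi^\beta$. We require the following.

- The coefficients of the fields depend only on $\xi$, and all $c_j$ have the same weight $w$.
- One of the fields is $\partial_y$, where $y$ is a coordinate of $\xi$ of weight and order one.
- Each field lowers orders by at most one, and its $\partial_{c_j}$-coefficients have order at least $M$.

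An element $g$ of the associated group $G_0$ acts by $(\xi,c)\mapsto(\xi g,\ c+\psi_g(\xi))$.

Add two variables $\kappa,\sigma$ of weight one, and fix a sufficiently large integer $D$. For a monomial $f=\kappa^a\sigma^b\xi^\beta$ put
$$r=D-\operatorname{weight}(f),\qquad \nu(f)=\max\{0,\ M-a-\max(b,|\beta|)\}.$$
Call $f$

- a *mask* if $r=0$, $a+b\ge M$ and $a+|\beta|\ge M$;
- a *coupler* if $r=w$ and $b\ge M$;
- *low* if $\nu(f)>0$.

The low monomials form a finite set independent of $D$, and the other monomials span an ideal. Define
$$\mathcal P=\operatorname{span}\{f: r\ge w,\ b+r-w\ge M\},$$
$$\mathcal Q=\operatorname{span}\{f: r\ge0,\ a+b+r\ge M,\ a+|\beta|+r\ge M\}.$$
For large $D$, both spaces contain all low monomials.

**Lemma 2.1.**

(a) The spaces $\mathcal P$, $\mathcal Q$ and $\mathcal Q\oplus\bigoplus_jc_j\mathcal P$ are invariant under $G_0$ and under translations in $\sigma,\kappa$. Moreover $\psi_{g,j}\mathcal P\subset\mathcal Q$ for every $g\in G_0$.

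(b) Up to constant factors:

- each monomial of $\mathcal P$ is an iterated $\sigma$-derivative of a coupler;
- each non-low monomial of $\mathcal Q$ is an iterated $\sigma$-derivative or an iterated $y$-derivative of a mask;
- each low monomial $f$ is the $\nu(f)$-th $\kappa$-derivative of a non-low monomial of $\mathcal Q$.

*Proof.* The base fields, $\partial_\sigma$ and $\partial_\kappa$ raise $r$ by one. They lower each of $b$, $a+b$ and $a+|\beta|$ by at most one. So they preserve $\mathcal P$ and $\mathcal Q$.

If $X$ is a base field, $Xc_j$ has weight $w-1$ and order at least $M$, so $(Xc_j)\mathcal P\subset\mathcal Q$. This gives the invariance of the third space. The last claim of (a) follows from $(c_jP)\circ g=(c_j+\psi_{g,j})(P\circ g)$.

For (b), use $\sigma^{r-w}f$ in the first case. In the second, use $\sigma^rf$ if $a+|\beta|\ge M$, and $y^rf$ if $a+b\ge M$. In the third, use $\kappa^{\nu(f)}f$. ∎

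We will adjoin a variable $z$ of weight $D+1$, with fields $f\partial_z$ for masks and $c_jf\partial_z$ for couplers. A *$\sigma$-sweep* displaces $\sigma$ by $0,1/D,\dots,1$ in turn, pauses at each position to run these fields, and returns. It adds to $z$ a linear combination of $\sigma$-translates of their coefficients. By Lagrange interpolation, it can add any linear combination of the $\sigma$-derivatives of those coefficients. We define *$y$-sweeps* in the same way.

Everything above, except the last item of (b), remains true if $\kappa$ is omitted.

## 3. Proof of Theorem D

In this section $M=2$, $J=15$, and $\kappa$ is omitted. Let $\xi=(x,y,v_1,v_2,\tau,\rho)$, with weights $1,1,1,1,2,2$ and all orders equal to one. There are $2\cdot7=14$ low monomials.

By Hermite interpolation, choose polynomials $\varphi_1,\dots,\varphi_{30}$, of degree at most $N$ say, such that
$$\varphi_i(l)=0,\qquad \int_0^l s\,\varphi_i(s)\,ds=4\delta_{il}\qquad(1\le i,l\le30).$$
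With $s=\tau^2(x^2+y^2)/\rho^3$, define the polynomials
$$F_i=xy\,\rho^{3N}\big(\rho\,\varphi_i(s)+\tau\,\varphi_{15+i}(s)\big),\qquad A_i=-\int_0^yF_i\,dy\qquad(1\le i\le15).$$
The fields
$$\partial_y,\quad\partial_{v_1},\quad\partial_{v_2},\quad v_1\partial_\tau,\quad v_2\partial_\rho,\quad\partial_x+\sum_i A_i\partial_{c_i}$$
form a base system with $w=6N+6$.

Below, $\delta$ denotes a first-order variation along a trajectory. Since $A_i$ is divisible by $x$, both $c$ and $\delta c$ are constant on any time interval on which $x\equiv0$.

**Lemma 3.1.** For every $a\in\mathbb R^{15}$ there is an admissible control of finite duration, taking $(0,c)$ to $(0,c+a)$, with the following property. For every variation of the control and of the initial point, the total change of $\delta c$ lies in $\mathbb Ra$.

*Proof.* Put $n=3N+6$. For fixed $\tau,\rho>0$, let $\Delta_l$ be the quarter disc $\{x,y\ge0,\ s\le l\}$. Every $F_i$ vanishes on $\partial\Delta_l$. In polar coordinates,
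$$\iint_{\Delta_l}xy\,\varphi_i(s)\,dx\,dy=\frac{\rho^6}{4\tau^4}\int_0^ls\,\varphi_i(s)\,ds=\delta_{il}\,\rho^6\tau^{-4}.$$
By Green's theorem, a circuit of $\partial\Delta_i$ adds $\rho^{n+1}\tau^{-4}e_i$ to $c$. A circuit of $\partial\Delta_{15+i}$ adds $\rho^n\tau^{-3}e_i$.

A *$k$-block* is run at $\tau=1$, $\rho=1/k$, $v_1=v_2=0$. It consists of $n+1$ positive circuits of $\partial\Delta_{15+i}$ and $nk$ negative circuits of $\partial\Delta_i$, all based at $x=y=0$. Its length is $O(k\cdot k^{-3/2})$. It adds $f_k(1/k,1)\,e_i$ to $c$, where
$$f_k(\rho,\tau)=(n+1)\rho^n\tau^{-3}-nk\,\rho^{n+1}\tau^{-4}.$$
At $(\rho,\tau)=(1/k,1)$,
$$f_k=k^{-n},\qquad\partial_\rho f_k=0,\qquad\partial_\tau f_k=(n-3)k^{-n}.\tag{1}$$

During a block, $v_1$, $v_2$ and the controls of $v_1\partial_\tau$, $v_2\partial_\rho$ all vanish. Hence $\delta\tau$ and $\delta\rho$ are constant. Integration by parts gives, for one circuit,
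$$\delta\oint A_j\,dx=[A_j\,\delta x]+\oint F_j\,(\delta x\,dy-\delta y\,dx)+\iint_{\Delta_l}(\delta\rho\,\partial_\rho F_j+\delta\tau\,\partial_\tau F_j).$$
The first two terms vanish. The third is the variation of $\iint_{\Delta_l}F_j$ with respect to $(\rho,\tau)$, because $F_j=0$ on the moving boundary. By (1), a block therefore changes $\delta c$ by $(n-3)\,\delta\tau$ times its increment of $c$. The same holds for a reversed block.

Write $a_i=\pm\sum_{j\ge0}d_{ij}2^{-jn}$, with integers $d_{ij}\ge0$ and $d_{ij}<2^n$ for $j\ge1$. The control is as follows.

1. Set $\tau=1$ and return $v_1$ to zero.
2. For $j=0,1,2,\dots$, set $\rho=2^{-j}$ and return $v_2$ to zero. Then, for each $i$, run $d_{ij}$ blocks with $k=2^j$ and the appropriate orientation.
3. Reset $\tau$ and $v_1$ to zero.

The $j$-th round of step 2 takes time $O(2^{-j/2})$. So step 2 ends in finite time, at $x=y=v_2=\rho=0$. The variation $\delta\tau$ is constant throughout step 2, and $x\equiv0$ outside the blocks. Since $\delta c$ is absolutely continuous, its total change is $(n-3)\,\delta\tau\cdot a$. ∎

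Now adjoin $\sigma$, and $z\in\mathbb R^{15}$ of weight $D+1$. Let $G$ be the Carnot group generated by the base fields together with
$$\partial_\sigma,\qquad f\,\partial_{z_i}\ \ (f\text{ a mask}),\qquad f\sum_ic_i\partial_{z_i}\ \ (f\text{ a coupler}).$$
Its Lie algebra contains every $\partial_{z_i}$, because $\sigma^2y^{D-2}$ is a mask. By Lemma 2.1(a), each $g\in G$ can be written as $\exp(\sigma_1\partial_\sigma)\,g'$, where $g'$ acts by
$$(\xi,c,\sigma,z)\mapsto\big((\xi,c)g_0,\ \sigma,\ z+Pc+Q\big),\qquad g_0\in G_0,\ P\in\mathcal P,\ Q\in\mathcal Q^{15}.$$

**A control with endpoint $g$.** Let $W\subset\mathbb R^{15}$ be the span of the coefficient vectors of the 14 low monomials in $Q$. Then $W\ne\mathbb R^{15}$. Choose a basis $a^1,\dots,a^m$ of $W$, and put $a^0=0$.

Let $g_j\in G_0$ be the result of running the controls of Lemma 3.1 for $a^1-a^0,\dots,a^j-a^{j-1}$ in turn, and put $\psi^j=\psi_{g_j}$. By that lemma, $\psi^j(0)=a^j$ and $d\psi^j(0)$ takes values in $W$.

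Let $\mathcal R$ be the quotient of $\mathbb R[\sigma,\xi]$ by the non-low monomials. It is a local ring. The classes of the $\psi^j$ lie in $W\otimes\mathcal R$ and reduce to a basis of $W$, so they form a basis of this free module. The class of $Q$ also lies in $W\otimes\mathcal R$, and $\mathcal P\to\mathcal R$ is onto. Hence there are $P_1,\dots,P_m\in\mathcal P$ such that
$$Q_0=Q-\sum_{j\ge1}P_j\psi^j\in\mathcal Q^{15}$$
contains no low monomial. Put $P_0=P-\sum_{j\ge1}P_j$. By Lemma 2.1(b), we can run the following control.

1. Translate $\sigma$ by $\sigma_1$.
2. Add $Q_0+P_0c$ to $z$, by a $\sigma$-sweep and a $y$-sweep.
3. For $j=1,\dots,m$, run the control of Lemma 3.1 for $a^j-a^{j-1}$, then add $(P_j\circ g_j^{-1})\,c$ to $z$ by a $\sigma$-sweep.
4. Use the base fields to reach $g_0$ in $G_0$.

As a function of the state after step 1, the increment of $z$ is
$$Q_0+P_0c+\sum_{j\ge1}P_j(c+\psi^j)=Pc+Q.$$
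So the endpoint is $g$.

**This control is abnormal.** Follow the trajectory that starts at $\sigma=-\sigma_1$, with all other coordinates zero. At every time, $\sigma=0$ or $\xi=0$. So every mask vanishes along the trajectory, together with its differential. The same is true of the couplers whenever $\sigma=0$.

Whenever $\sigma\ne0$, we have $c\in W$, and $\delta c\in W$ by Lemma 3.1. Thus $\frac d{dt}\delta z\in W$ almost everywhere, for every variation of the control.

If the differential of the endpoint map were onto, the final value of $\delta z$ could be arbitrary, since every $\partial_{z_i}$ belongs to the Lie algebra. As $W\neq\mathbb R^{15}$, the differential is not onto. This proves Theorem D. ∎

## 4. A system that adds fractions

We turn to Theorem C. Fix a large $M$ and put $\mu=M+1$. Choose polynomials with rational coefficients as follows:

- $\chi(0)=0$, $\chi(1)=1$, and $\chi'$ vanishes to order $M$ at $0$ and at $1$;
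- $\chi_i(s)=\delta_{il}+O((s-l^\mu)^M)$ near $s=l^\mu$, for $i=1,2,3$ and $l=0,1,2,3$.

Put
$$Y(k,y)=y\sum_{i=0}^{M-1}(1-ky)^i,\qquad e(m)=\left(\binom m0,\dots,\binom m{J-1}\right).$$
Then $kY=1-(1-ky)^M$. So $Y$ turns a rough approximation $y$ of $1/k$ into a very accurate one.

Let $\xi=(x,p,y,\rho,\tau,k,m)$, with weights $1,1,1,1,\mu,\mu N,\mu N$ and orders $1,1,1,1,1,M,M$. Low monomials do not involve $k$ or $m$. **We take $J$ to be the number of low monomials**, which depends only on $M$. Give each $c_j$ the weight $w=\mu N'$. The base fields are $\partial_p$, $\partial_y$, $\partial_\rho$, $-\rho^M\partial_\tau$ and
$$X=\partial_x+\partial_x\Big[\chi\Big(\frac{x^\mu}\tau\Big)\Big]\Big(\tau^N\chi_2\,\partial_k+\tau^N\chi_3\,\partial_m+\tau^{N'}\chi_1\,Y\Big(\frac k{\tau^N},\frac{yp^M}\tau\Big)\,e\Big(\frac m{\tau^N}\Big)\cdot\partial_c\Big),$$
where each $\chi_i$ is evaluated at $p^\mu/\tau$. Choose $N$, and then $N'\ge M$, so large that $X$ is polynomial. The coefficients of $X-\partial_x$ are divisible by $x^M$, so this is a base system.

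At $\tau=1$, a passage of $x$ from $0$ to $1$ has the following effect:

| Setting | Effect |
|---|---|
| $p=0$ | none |
| $p=1$ and $y=1/k$ | adds $e(m)/k$ to $c$ |
| $p=2$ | adds $1$ to $k$ |
| $p=3$ | adds $1$ to $m$ |

Let $\xi_0$ be the point with $\tau=1$ and all other coordinates zero.

Let $G$ be the rational Carnot group generated by the base fields, $\partial_\sigma$, $\partial_\kappa$, the fields $f\partial_z$ for masks $f$, and the fields $c_jf\partial_z$ for couplers $f$. Here $z$ is a scalar of weight $D+1$, and $\partial_z$ is central. By Lemma 2.1, $G$ is parametrized by
$$(g_0,\sigma_1,\kappa_1,P,Q)\in G_0\times\mathbb R^2\times\mathcal P^J\times\mathcal Q.$$
Such an element first adds $Q+\sum c_jP_j$ to $z$. It then applies $g_0$ and translates $(\sigma,\kappa)$ by $(\sigma_1,\kappa_1)$. Haar measure is the product measure in these coordinates.

**Conventions.** The group is now fixed. We introduce an integer $K$ and a number $h>0$, and put
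$$L=\operatorname{lcm}(1,\dots,K),\qquad R=K^4,\qquad T=5R,\qquad I=[R+3,2R].$$
We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\le CK^CB$ with $C$ independent of $K$ and $h$. We always assume $K\ge C$ and $h\le C^{-1}K^{-C}$ for a large such $C$. The system is triangular, so all transformations in $B_{2T}$ have coefficients $\lesssim1$.

### Legal controls

Along a control, let $x,p,y,\rho,v,\sigma,\kappa$ denote the primitives, vanishing at time zero, of the controls of
$$X,\quad\partial_p,\quad\partial_y,\quad\partial_\rho,\quad-\rho^M\partial_\tau,\quad\partial_\sigma,\quad\partial_\kappa .$$
Add two auxiliary controls, which do not act on $G$, with primitives $\omega_1,\omega_2$. Define approximate counters
$$\tilde k=\int_0^t6x(1-x)\,\ell_2(p)\,dx,\qquad\tilde m=\int_0^t6x(1-x)\,\ell_3(p)\,dx,$$
where $\ell_i$ is the cubic with $\ell_i(l)=\delta_{il}$ for $l=0,1,2,3$.

Let $\rho^*$ and $v^*$ be the following piecewise linear functions, both starting at $0$. The function $\rho^*$ rises to $1$ on $[R,R+1]$ and returns to $0$ on $[R+2,R+3]$. The function $v^*$ rises to $1$ on $[R+1,R+2]$. Both are constant elsewhere.

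Consider these equations:

| Times | Equations |
|---|---|
| $[0,T]$ | $\kappa=h\omega_1$ |
| $[0,R+3]\cup[2R,T]$ | $\sigma=0$ |
| $[0,2R]$ | $\rho=\rho^*$ and $v=v^*$ |
| $[R,2R]$ | $x,\ p,\ y,\ \tilde k,\ \tilde m$ all equal $0$ |

On $[0,R]$ we also impose
$$x(1-x)\,p(p-1)(p-2)(p-3)=0,\tag{2}$$
$$x(1-x)\,p(p-2)(p-3)\,(\tilde ky-1)=0,\tag{3}$$
$$\tilde k^2+(\omega_2+K+\tfrac12)^2=(K+\tfrac12)^2.\tag{4}$$

An admissible control on $[0,T]$ is *exact* if it satisfies all these equations. It is *legal* if it satisfies each of them within $h^2$. **The equations do not depend on $M$.**

**Lemma 4.1.** For each legal control there is $c^*\in L^{-1}\mathbb Z^J$, with $|c^*|\lesssim1$, having the following property. Start the base system at any point with $|\xi-\xi_0|_\infty\le h$, $k=m=0$ and $c=0$, and let $\tau_0$ be the initial value of $\tau$. Then throughout $I$ the state satisfies
$$x,p,y,\rho,\tau=\tilde O(h),\qquad k,m=\tilde O(h^M),\qquad c=\tau_0^{N'}c^*+\tilde O(h^M).$$

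*Proof.* The first four state variables differ from the primitives $x,p,y,\rho$ by constants $x_0,p_0,y_0,\rho_0$ of size at most $h$. On $[0,R]$ we therefore have $\tau=\tau_0+\tilde O(h^M)$. Put
$$\hat k=k/\tau_0^N,\qquad\hat m=m/\tau_0^N,\qquad\hat c=c/\tau_0^{N'},\qquad\phi=\chi\big((x+x_0)^\mu/\tau_0\big).$$
Up to errors $\tilde O(h^M)\,dt$, the equations of motion on $[0,R]$ are
$$d\hat k=\chi_2\,d\phi,\qquad d\hat m=\chi_3\,d\phi,\qquad d\hat c=\chi_1\,Y(\hat k,\hat y)\,e(\hat m)\,d\phi.$$
Here each $\chi_i$ is evaluated at $(p+p_0)^\mu/\tau_0$, and $\hat y=(y+y_0)(p+p_0)^M/\tau_0$.

An *excursion* is a component of $\{t\in[0,R]:\operatorname{dist}(x(t),\{0,1\})>h\}$. The times $0$ and $R$ lie in no excursion. Outside the excursions, $\dot\phi=O(h^M)$.

On an excursion, $|x(1-x)|\ge h/2$. By (2), $p$ stays within $O(h)$ of a single $l\in\{0,1,2,3\}$, which we call the *type* of the excursion. Thus $\chi_i=\delta_{il}+O(h^M)$ there.

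If $x$ has the same value at both ends of an excursion, the increment of $\phi$ is exactly zero. Otherwise $x$ passes between $h$ and $1-h$, and the increment is $\pm1+O(h^M)$. We call such an excursion a *crossing*. There are at most $2R$ crossings.

Let $k^*$ and $m^*$ be the signed numbers of completed crossings of types 2 and 3. Outside the excursions, and on excursions of type 1, integration gives
$$(\hat k,\hat m)=(k^*,m^*)+\tilde O(h^M).$$
The same argument, with $3x^2-2x^3$ in place of $\phi$, gives
$$(\tilde k,\tilde m)=(k^*,m^*)+\tilde O(h)$$
at those times.

On an excursion of type 1, equation (3) now gives $k^*y=1+\tilde O(h)$, so $k^*\neq0$. Equation (4) gives $|k^*|\le K$. Also $\hat y=y+\tilde O(h)$, so $Y(\hat k,\hat y)=1/k^*+\tilde O(h^M)$. Hence
$$d\hat c=\frac{e(m^*)}{k^*}\,d\phi+\tilde O(h^M)\,dt$$
on that excursion. At all other times, $d\hat c=\tilde O(h^M)\,dt$.

Let $c^*$ be the signed sum of $e(m^*)/k^*$ over the crossings of type 1. Then $c^*\in L^{-1}\mathbb Z^J$, $|c^*|\lesssim 1$, and $\hat c(R)=c^*+\tilde O(h^M)$. This vector does not depend on the starting point. At time $R$, legality forces $k^*=m^*=0$.

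On $[R,2R]$ we have $x+x_0=O(h)$, so $k$, $m$ and $c$ change by $\tilde O(h^M)$. Finally, for $t\in I$,
$$\tau(t)=\tau_0-\int_0^t(\rho+\rho_0)^M\,dv=\tau_0-\int_0^t(\rho^*)^M\,dv^*+\tilde O(h)=\tilde O(h),$$
where $v$ was replaced by $v^*$ through an integration by parts. ∎

Let $\mathcal C=L^{-1}\{0,\dots,L-1\}^J$.

**Lemma 4.2.** For each $c^*\in\mathcal C$ there is an admissible control on $[0,R+3]$, using only the base fields and $\omega_2$, that satisfies all the equations on that interval and takes $(\xi_0,0)$ to $(0,c^*)$. Its endpoint $g\in G_0$ has two further properties.

(i) The expansion of $\psi_g-\tau^{N'}c^*$ at $\xi_0$ contains only monomials of order at least $M$.

(ii) For every $\beta$, the polynomial $(\xi-\xi_0)^\beta\circ g^{-1}$ has order at least $|\beta|$ at $0$.

*Proof.* The vectors $e(0),\dots,e(J-1)$ form a basis of $\mathbb Z^J$. The fractions $1/k$ with $k\le K$ generate $L^{-1}\mathbb Z$. So
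$$c^*=\sum_{m=0}^{J-1}\sum_{k=1}^K a_{km}\,\frac{e(m)}k$$
with integers $a_{km}$. We can take $0\le a_{km}<k$ for $k\ge2$, and then $\sum|a_{km}|=O(K^2)$.

Use the loops
$$(x,p):\quad(0,0)\to(0,l)\to(1,l)\to(1,0)\to(0,0)$$
and their reverses. Loops with $l=2,3$ set the counters. Loops with $l=1$ and $y=1/k$ add the terms of the sum. At the end, return $k$, $m$ and $y$ to zero.

This takes $O(K^2)$ loops and keeps $|\tilde k|\le K$. After slowing down by a factor $O(K)$, we can satisfy (4) with $|\dot\omega_2|\le1$. The total time is less than $R$. On $[R,R+3]$, follow $\rho^*$ and $v^*$.

Extended by zero, this control is legal for every small $h$. Apply Lemma 4.1 with $K$ fixed and $h\to0$. On the subspace $\{k=m=0\}$, the polynomial $\psi_g-\tau^{N'}c^*$ and the increments of $k$ and $m$ then vanish to order $M$ at $\xi_0$. Since $k$ and $m$ have order $M$, this proves (i).

The map $g$ sends $\xi_0$ to $0$ and induces a diffeomorphism in the variables $(x,p,y,\rho,\tau)$. The increments of $k$ and $m$ depend only on these variables. So $k\circ g^{-1}$ and $m\circ g^{-1}$ have order at least $M$ at $0$, and (ii) follows. ∎

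## 5. Endpoints of legal controls

The space $\mathcal Q$ is stable under lowering the exponent of $\tau$. So its elements can be expanded, with the same set of exponents, about either $o=0$ or $o=\xi_0$. If $Q_f$ is the coefficient of $f=\kappa^a\sigma^b(\xi-o)^\beta$, put
$$\|Q\|_o=\max_f h^{-\nu(f)}|Q_f|.$$
Since $N'\ge M$, we have $\tau^{N'}\mathcal P\subset\mathcal Q$. For an element $(g_0,\sigma_1,\kappa_1,P,Q)$ of $G$ and a vector $c^*$, put
$$E=Q-\tau^{N'}\sum_jc_j^*P_j\in\mathcal Q.$$
The next two lemmas give matching outer and inner descriptions of the endpoints.

**Lemma 5.1.** The endpoint of a legal control satisfies $\|E\|_{\xi_0}\lesssim1$, with $c^*$ as in Lemma 4.1.

*Proof.* All coefficients of $E$ are $\lesssim1$, so only the low ones need attention. Split the increment of $z$ into the part accumulated during $I$ and the rest. This gives $E=E'+E''$, with $E'$ coming from $I$.

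Start with $|\sigma|,|\kappa|\le h$, $|\xi-\xi_0|\le1$ and $|c|\le1$. Outside $I$ the state has $\sigma,\kappa=\tilde O(h)$, so all masks and couplers are $\tilde O(h^M)$. Thus $E''=\tilde O(h^M)$ on this box. By rescaling and the equivalence of norms on polynomials of bounded degree, its coefficients are $\tilde O(h^{M-a-b})$.

Now start with $|\kappa|\le h$, $|\sigma|\le1$, and $(\xi,c)$ as in Lemma 4.1. During $I$, every mask is $\tilde O(h^M)$, because $a+|\beta|\ge M$. During $I$ we also have $c=\tau_0^{N'}c^*+\tilde O(h^M)$. Hence $E'=\tilde O(h^M)$ on this box. Low monomials do not involve $k$ or $m$, so the low coefficients of $E'$ are $\tilde O(h^{M-a-|\beta|})$.

Both bounds are $\tilde O(h^{\nu(f)})$. ∎

**Lemma 5.2.** There is a small number $\lambda\gtrsim1$ with the following property. Suppose that $g_0$ lies in the unit ball of $G_0$, that $|P|\le\lambda$, and that $\|E\|_{\xi_0}\le\lambda$ for some $c^*\in\mathcal C$. Then $(g_0,0,0,P,Q)$ is the endpoint of an exact control that vanishes on $[T-1,T]$.

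*Proof.* Run the control of Lemma 4.2, reaching $g\in G_0$. Perform a $\sigma$-sweep during $I$, and a $y$-sweep just after time $2R$. At each pause of these sweeps, also let $\kappa=h\omega_1$ visit $0,h/D,\dots,h$ and return to zero. Then retrace the base control to undo $g$, and move to $g_0$. This control is exact and ends before time $T-1$.

By interpolation, the sweeps can add the derivatives $h^i\partial_\kappa^i\partial_\sigma^{i'}$ and $h^i\partial_\kappa^i\partial_y^{i'}$ of the coefficients of the $z$-fields, using controls bounded independently of $K$ and $h$. By Lemma 2.1(b), they can therefore add
$$\Big(Q'+\sum_j c_jP_j'\Big)\circ g$$
to $z$ whenever $\|Q'\|_0$ and $|P'|$ are at most a fixed positive constant. We need
$$P'=P\circ g^{-1},\qquad Q'=\Big(Q-\sum_jP_j\psi_{g,j}\Big)\circ g^{-1}.$$
Clearly $|P'|\lesssim\lambda$.

By Lemma 4.2(i), $Q-\sum P_j\psi_{g,j}$ has the same low coefficients at $\xi_0$ as $E$. Its other coefficients are $\lesssim\lambda$. Since $\nu$ is nonincreasing in $|\beta|$, Lemma 4.2(ii) gives $\|Q'\|_0\lesssim\lambda$. So it suffices to take $\lambda=C^{-1}K^{-C}$ with $C$ large. ∎

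We now tie $K$ to $h$. Let $V=\sum_{f\text{ low}}\nu(f)$, and note that $\nu(1)=M$. For small $h$, put
$$\varepsilon=h^{M/2},$$
and let $K$ be the least integer with $L^Jh^V\ge\varepsilon$.

Then $K\to\infty$ as $h\to0$. By Chebyshev's bound $L\ge e^{cK}$, we have $K=O(\log(1/h))$. Thus every factor hidden in $\lesssim$ is at most a power of $\log(1/h)$. Increasing $K$ by one multiplies $L$ by at most $K+1$, so
$$\varepsilon\le L^Jh^V\lesssim\varepsilon.\tag{5}$$

Let $G_1$ be the subgroup $\{\sigma_1=\kappa_1=0\}$ of $G$. Let $\Omega\subset G_1$ be the compact set of elements described in Lemma 5.2, and let $I_\varepsilon=\exp([-\varepsilon,\varepsilon]\partial_z)$.

**Proposition 5.3.**

(a) The endpoints of legal controls lie in a subset of $G$ of measure $\lesssim h^{M/2}$.

(b) The set $\Omega I_\varepsilon$ has measure $\gtrsim1$ in $G_1$.

*Proof.* (a) All coordinates of such an endpoint are $\lesssim1$. There are $\lesssim L^J$ possible vectors $c^*$. For fixed $P$ and $c^*$, Lemma 5.1 confines $Q$ to a box of volume $\lesssim h^V$. Now use (5).

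(b) Let $\operatorname{Jet}(Q)\in\mathbb R^J$ be the vector of low coefficients of $Q$ at $\xi_0$. Let $A$ be the $J\times J$ matrix with columns $\operatorname{Jet}(\tau^{N'}P_j)$.

In the expansion at $\xi_0$, the polynomial $\tau$ is a unit modulo the non-low monomials. So $P\mapsto A$ is a fixed surjective linear map. Choose $P$ uniformly at random in the ball $|P|\le\lambda$. Then $A$ has entries at most $1$ in absolute value, and has a probability density $\lesssim1$.

Let $\Pi\subset\mathbb R^J$ be the centred box with half-side $\varepsilon$ in the direction $f=1$, and half-sides $\lambda h^{\nu(f)}$ in the other directions. By (5),
$$\mathfrak m:=L^J\operatorname{vol}\Pi\gtrsim L^Jh^{V-M}\varepsilon\ge1.$$
For fixed $g_0$ and $P$, the values of $\operatorname{Jet}(Q)$ on $\Omega I_\varepsilon$ cover $A\mathcal C+\Pi$. Over each such value, the remaining coefficients of $Q$ fill a cube of side $2\lambda$. It therefore suffices to prove that $\mathbb E\operatorname{vol}(A\mathcal C+\Pi)\gtrsim1$.

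Let $n(A)$ be the number of $v\in L^{-1}\mathbb Z^J$ with $|v|_\infty<1$ and $Av\in2\Pi$. No point lies in more than $n(A)$ of the boxes $Ac^*+\Pi$, so
$$\operatorname{vol}(A\mathcal C+\Pi)\ge \mathfrak m/n(A).$$
For $v\ne0$, the condition $Av\in2\Pi$ confines each row of $A$ to a slab. Its probability is therefore $\lesssim|v|^{-J}\operatorname{vol}\Pi$. The sum of $|v|^{-J}$ over the nonzero $v$ in question is $O(L^J\log L)$, and $\log L\lesssim1$. Hence $\mathbb E\,n(A)\lesssim1+\mathfrak m$. By Jensen's inequality,
$$\mathbb E\operatorname{vol}(A\mathcal C+\Pi)\gtrsim\frac{\mathfrak m}{1+\mathfrak m}\gtrsim1.\qquad∎$$

## 6. Proof of Theorem C

Illegal controls could fill the gaps found in Proposition 5.3. We enlarge the group so that the endpoint of a control certifies its legality. The cost in volume will be a power of $h$ independent of $M$.

Let
$$(T_0,\dots,T_6)=(0,\ R,\ R+1,\ R+2,\ R+3,\ 2R,\ T).$$
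On each interval $[T_{i-1},T_i]$, each equation of Section 4 has the form $F=0$. Here $F$ is a polynomial in $t$, $\tilde k$, $\tilde m$ and the nine primitives $x,p,y,\rho,v,\sigma,\kappa,\omega_1,\omega_2$. Its degree is bounded by an absolute constant, and its coefficients are $\lesssim1$.

Add six more controls, with primitives $\theta_1,\dots,\theta_6$, which we call clocks. Their intended values are
$$\theta_i^*(t)=\min(t,\ 2T_i-t).$$
In particular $\theta_6^*=t$. The functions $(t-T_{i-1})_+$ and $(T_i-t)_+$ are affine combinations of the $\theta_j^*$. So there are quadratic polynomials $w_i$ with
$$w_i(\theta^*(t))=(t-T_{i-1})_+\,(T_i-t)_+.$$
Define
$$\Phi=\sum_i\big|\theta_i(T)-\theta_i^*(T)\big|+\sum_i\Big|\int_0^T\theta_i\,d\theta_6-\int_0^T\theta_i^*\,dt\Big|+\sum_{i,F}\Big|\int_0^Tw_i(\theta)\,F^2\,d\theta_6\Big|.$$
In the last sum, $F$ runs over the equations imposed on the $i$-th interval, with $t$ replaced by $\theta_6$.

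By the shuffle formula, each expression inside an absolute value is an affine combination of iterated integrals of these 15 controls. The lengths of those integrals are bounded by an absolute constant $s_0$.

Iterated integrals of length at most $s_0$ are polynomial functions of the endpoint in the free nilpotent Lie group $\mathbb F$ of rank 15 and step $s_0$ [Ch]. Thus $\Phi$ is a continuous function on $\mathbb F$. The homogeneous dimension $d_0$ of $\mathbb F$ is an absolute constant.

**Lemma 6.1.** For small $h$, every admissible control on $[0,T]$ with $\Phi\le h^9$ is legal.

*Proof.* Put $\eta=h^9$. The first sum in $\Phi$ gives $\int|1-\dot\theta_6|\le\eta$. Since $\theta_i$ is 1-Lipschitz, it also gives
$$\theta_i(t)\le\min\big(t,\ \theta_i(T)+T-t\big)\le\theta_i^*(t)+\eta.$$
Together with this inequality, the second sum gives $\int|\theta_i-\theta_i^*|\,dt\lesssim\eta$. The third sum then gives
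$$\int_{T_{i-1}}^{T_i}(t-T_{i-1})(T_i-t)\,F^2\,dt\lesssim\eta.$$
Along the control, both $F$ and its Lipschitz constant are $\lesssim1$. If $|F|$ attains the value $\zeta$ on this interval, it is at least $\zeta/2$ on a subinterval of length $\gtrsim\zeta$. So $\zeta^4\lesssim\eta$, and $\zeta\le h^2$ for small $h$. ∎

Let $\hat G\subset G\times\mathbb F$ be the group obtained by letting all our controls act on both factors. A control acts trivially on a factor where it has not been defined. Then $\hat G$ is a rational Carnot group, with one first-layer basis vector for each control. It does not depend on $h$ or $K$.

We may assume $D\ge s_0$. Brackets of length $D+1$ then vanish in $\mathbb F$, so $Z=(\partial_z,0)$ is a rational central vector in the layer of degree $s=D+1$.

The kernel $\Lambda$ of $\hat G\to G$ is a dilation-invariant subgroup of $\mathbb F$. Its homogeneous dimension is at most $d_0$.

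For the rest of this section, balls are taken in $\hat G$. Let $U=\{\Phi\le h^9\}\subset\hat G$. This set is invariant under $\exp(\mathbb RZ)$.

**Upper bound.** By Lemma 6.1 and Proposition 5.3(a), the projection of $B_T\cap U$ to $G$ has measure $\lesssim h^{M/2}$. Each fibre lies in a translate of $B_{2T}\cap\Lambda$, which has measure $\lesssim1$. Therefore
$$\operatorname{vol}(B_T\cap U)\lesssim h^{M/2}.\tag{6}$$

**Lower bound.** Put $\delta=h^{10}$. Take a control from Lemma 5.2, and give it the clocks $\theta^*$. It has $\Phi=0$.

Replace its last $3\delta$ units of time by an arbitrary admissible control. Then $\Phi\lesssim\delta$, so the endpoint lies in $B_T\cap U$. In those $3\delta$ units we can translate $\sigma$ and $\kappa$ by any amounts in $[-\delta,\delta]$, and then multiply by any element of $B_\delta\cap\Lambda$.

By Proposition 5.3(b), there is consequently a subset of $G$ of measure $\gtrsim\delta^2$ over which every fibre of $B_TI_\varepsilon\cap U$ contains a translate of $B_\delta\cap\Lambda$. Hence
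$$\operatorname{vol}(B_TI_\varepsilon\cap U)\gtrsim\delta^{d_0+2}.\tag{7}$$

**Conclusion.** Let $C_0=10(d_0+2)+1$, an absolute constant, and take $M>2C_0$. By (6) and (7),
$$\operatorname{vol}(B_TI_\varepsilon\setminus B_T)\gtrsim h^{C_0-1}.$$
Dilate by $1/T$. This maps $I_\varepsilon$ into itself and divides volumes by at most a power of $\log(1/h)$. For all small $h$ we obtain
$$\operatorname{vol}(B_1I_\varepsilon\setminus B_1)\ge h^{C_0}=\varepsilon^{2C_0/M}.$$
Taking $M\ge2C_0/\alpha$ as well proves Theorem C. ∎

## 7. Word metrics and nilmanifolds

We use Pansu's theorem in the following form ([Pa]; see also [Br]).

> Let $\Gamma$ be a lattice in a simply connected nilpotent Lie group $N$, with abelianization $\pi:N\to\mathbb R^q$. Give $\Gamma$ a word metric, or the metric induced by a $\Gamma$-invariant Riemannian metric on $N$. Then the ball of radius $n$ in $\Gamma$ has
> $$\Big(\frac{\operatorname{vol}B^\infty}{\operatorname{vol}(\Gamma\backslash N)}+o(1)\Big)\,n^d$$
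> elements. Here $B^\infty$ is the Carnot–Carathéodory unit ball of the stable norm in the associated graded group. Both volumes are Lebesgue measure in exponential coordinates, for a basis adapted to the lower central series. For a word metric, the unit ball of the stable norm is the convex hull of $\pi(S)$.

We may assume $\alpha<1$. Since $\alpha$ is arbitrary, it suffices to obtain an excess of $c\,n^{d-\alpha}$ for some $c>0$.

### Proof of Theorem A

Let $G$, $Z$ and $s$ now be given by Theorem C. Let $H$ be the filiform Carnot group with basis $Y_0,\dots,Y_{s-1}$, generators $Y_0,Y_1$, and brackets $[Y_0,Y_i]=Y_{i+1}$ for $1\le i\le s-2$. Put $\bar H=H/\exp(\mathbb RY_{s-1})$. Form the central product
$$N=(G\times H)/\exp\big(\mathbb R(Z,-Y_{s-1})\big).$$
Central products that identify vectors of different degrees were used for Dehn functions in [LPT].

The generators of $G$ and $H$ give generators $X_1,\dots,X_q$ of $N$, which project to a basis of its abelianization. The ball $B_n^N$ is the image of $B_n^G\times B_n^H$.

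The bracket $[Y_0,Y_{s-2}]=Z$ lies in the $s$-th term of the lower central series, so it vanishes in the associated graded algebra. Thus the graded group of $N$ is $G\times\bar H$. Its $\ell^\infty$ unit ball is $B^\infty=B_1^G\times B_1^{\bar H}$.

Consider the projection $N\to\bar H$, whose kernel is $G$. Over each point of $B_n^{\bar H}$, the fibre of $B_n^N$ contains a translate of $B_n^G$. For some $c>0$, the ball $B_{n/2}^H$ contains $\exp(tY_{s-1})$ whenever $|t|\le cn^{s-1}$. So over each point of $B_{n/2}^{\bar H}$, the fibre contains a translate of $B_n^GI_{cn^{s-1}}$.

This last set is the dilate by $n$ of $B_1^GI_{c/n}$. Theorem C therefore gives, for all large $n$,
$$\operatorname{vol}B_n^N\ge n^d\big(\operatorname{vol}B^\infty+c'n^{-\alpha}\big).\tag{8}$$

Since $N$ is rational, the elements $\exp X_i$ generate a lattice $\Gamma$, and $\pi(\Gamma)=\mathbb Z^q$. Choose a bounded Borel fundamental domain $\mathcal F\ni1$ for its left action, with $\pi(\mathcal F)\subset[0,1)^q$. Define
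$$S=\Gamma\cap\mathcal F\,B_1^N\,\mathcal F^{-1}.$$
This set is finite and symmetric, and contains $1$ and every $\exp X_i$. By construction, $\mathcal FB_1^N\subset S\mathcal F$. Hence $B_n^N\subset S^n\mathcal F$, and
$$|S^n|\operatorname{vol}\mathcal F\ge\operatorname{vol}B_n^N.\tag{9}$$

On one hand, $\pi(S)\subset(-2,2)^q\cap\mathbb Z^q$. On the other hand, $B_1^N\subset S\mathcal F$. Together these give $\pi(S)=\{-1,0,1\}^q$.

So the stable norm is $\ell^\infty$, and $c_S=\operatorname{vol}B^\infty/\operatorname{vol}\mathcal F$. Theorem A follows from (8) and (9). ∎

### Proof of Theorem B

It suffices to find a smooth metric $g$ on $\Gamma\backslash N$ such that
$$|\pi(\gamma)|_\infty\le d_g(1,\gamma)\le|\gamma|_S+C\qquad(\gamma\in\Gamma).\tag{10}$$
Indeed, the stable norm is then $\ell^\infty$, so $\operatorname{Asvol}(g)=c_S\operatorname{vol}_g(\Gamma\backslash N)$. Also $B_g(\rho)\supset S^{\lfloor\rho-C'\rfloor}\mathcal F$, so Theorem A gives the required excess.

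We prescribe the stable norm by closed forms, as in [BB]. A horseshoe allows a path to change generators at no cost in length.

The manifold $\Gamma\backslash N$ is orientable, of dimension $j+1\ge3$. Embed in it the complete directed graph on the vertex set $S$, loops included. Place all vertices in a small ball around the base point, and let the edge $s\to s'$ represent $s'\in\Gamma$.

Choose increasing affine maps $a_s$, for $s\in S$, from $[0,1]$ onto disjoint subintervals of $(0,1)$. Thicken each vertex to a box $[-\frac14,\frac14]\times[0,1]^j$, and each edge to a tube $[\frac14,\frac34]\times[0,1]^j$. Attach the tube $s\to s'$

- to the outgoing face of box $s$ by $w\mapsto(a_{s'}(w_1),w_2,\dots,w_j)$;
- to the incoming face of box $s'$ by $w\mapsto(w_1,a_s(w_2),w_3,\dots,w_j)$.

These maps preserve orientation, so the thickening can be realized by tubular neighbourhoods. Let $O$ be the interior of the union. The first coordinate defines a function $t:O\to\mathbb R/\mathbb Z$ and a vector field $\partial_t$.

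Start in the middle of a box with $w_1=a_{s_1}\circ\dots\circ a_{s_n}(\frac12)$ and all other $w_i=\frac12$. The flow of $\partial_t$ then visits the boxes $s_1,\dots,s_n$ at unit time intervals. All these orbit segments lie in one compact set $O'\subset O$.

Define closed forms $\eta_i=\phi_i\,dt$ on $O$ as follows. On box $s$, put $\phi_i=\pi_i(s)$. On the tube $s\to s'$, let $\phi_i$ be a smooth monotone function of $t$ that goes from $\pi_i(s)$ to $\pi_i(s')$, is constant near both ends, and has their average as its mean. Then $|\phi_i|\le1$.

The integral of $\eta_i$ along the edge $s\to s'$ is $\frac12(\pi_i(s)+\pi_i(s'))$. This differs from $\pi_i(s')$ by a coboundary. So $\eta_i$ represents the restriction to $O$ of the class $\pi_i\in H^1(\Gamma\backslash N;\mathbb R)$. Hence it agrees near $O'$ with a global closed form in that class, which we again call $\eta_i$.

Near $O'$, choose a metric for which $\partial_t$ is a unit vector orthogonal to $\ker dt$. There $|\eta_i|\le1$. Elsewhere, choose a metric so large that $|\eta_i|\le1$. Patch the dual metrics by a partition of unity, keeping the first one on $O'$. This preserves the inequalities $|\eta_i|\le1$.

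The forms $\eta_i$ give the lower bound in (10). The orbit segments give the upper bound. ∎

## References

[Ag] A. Agrachev, *Some open problems*, in Geometric Control Theory and Sub-Riemannian Geometry, Springer INdAM Series 5, 2014.

[BB] I. Babenko, F. Balacheff, *Sur la forme de la boule unité de la norme stable unidimensionnelle*, Manuscripta Math. 119 (2006).

[BLD] E. Breuillard, E. Le Donne, *On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry*, Proc. Natl. Acad. Sci. USA 110 (2013).

[Bo] C. Bodart, *Intermediate geodesic growth in virtually nilpotent groups*, arXiv:2306.10381.

[Br] E. Breuillard, *Geometry of locally compact groups of polynomial growth and shape of large balls*, Groups Geom. Dyn. 8 (2014).

[BV] F. Boarotto, D. Vittone, *A dynamical approach to the Sard problem in Carnot groups*, J. Differential Equations 269 (2020).

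[Ch] K.-T. Chen, *Integration of paths, geometric invariants and a generalized Baker–Hausdorff formula*, Ann. of Math. 65 (1957).

[Gi] Gianella, *On the asymptotics of the growth of nilpotent groups*, doctoral thesis, ETH Zürich, 2017.

[Ku] I. Kupka, *Counterexample to the Morse–Sard theorem in the case of infinite-dimensional manifolds*, Proc. Amer. Math. Soc. 16 (1965).

[LLNPR] E. Le Donne, A. Lerario, L. Nalon, N. Paddeu, L. Rizzi, *Sard property for rank 2 polarizations in metabelian Lie groups*, arXiv:2607.12530.

[LMOPV] E. Le Donne, R. Montgomery, A. Ottazzi, P. Pansu, D. Vittone, *Sard property for the endpoint map on some Carnot groups*, Ann. Inst. H. Poincaré C 33 (2016).

[LPT] C. Llosa Isenrich, G. Pallier, R. Tessera, *Cone-equivalent nilpotent groups with different Dehn functions*, Proc. London Math. Soc. 126 (2023).

[LRT] A. Lerario, L. Rizzi, D. Tiberio, *A sub-Riemannian endpoint map with no regular values*, arXiv:2609.05991.

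[Pa] P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983).

[St] M. Stoll, *On the asymptotics of the growth of 2-step nilpotent groups*, J. London Math. Soc. 58 (1998).

[Ve] C. Vernicos, *The macroscopic spectrum of nilmanifolds with an emphasis on the Heisenberg groups*, arXiv:math/0210393.

[WZ] B. Wang, I. Zelenko, *An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps*, arXiv:2610.24080.
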